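\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\WF}{\operatorname{WF}_h}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Strichartz estimates and sharp resonance gaps]
{Strichartz estimates and sharp resonance gaps for almost every metric with hyperbolic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for almost every metric on a manifold with Euclidean or hyperbolic ends, a hyperbolic trapped set of any size gives an essential spectral gap of at least half the classical escape rate. In negative curvature we show that the gap is exactly this number. Thus Zworski's spectral gap conjecture and the variable curvature form of the Jakobson--Naud conjecture hold for almost every metric, in every dimension. As a consequence, the loss of $1/p$ derivatives in the Strichartz estimates of Burq, G\'erard and Tzvetkov can be reduced to a logarithm for these metrics, and removed if the curvature is nonpositive. No pressure condition is assumed.
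\end{abstract}

\maketitle

\section{Introduction and main results}

In \cite{BGT}, Burq, G\'erard and Tzvetkov obtained the universal Strichartz estimates
\begin{equation}\label{i.1}
\|e^{it\Delta_g}f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\|f\|_{H^{1/p}(M)}
\end{equation}
on compact manifolds of dimension $n\ge2$, for the exponents
\begin{equation}\label{i.2}
n(1/2-1/q)=2/p,\qquad 2\le p\le\infty,\quad q<\infty .
\end{equation}
Huang and Sogge \cite{HS} extended \eqref{i.1} to $H_V=-\Delta_g+V$ with $V$ singular. They also asked whether the loss can be reduced in a wide class of geometries, and in negative curvature in particular. On compact manifolds of nonpositive curvature a logarithmic gain was later found in \cite{BHS} and \cite{HS2}.

If $M$ has ends through which waves escape, one can hope to remove the loss altogether, and the difficulty comes from the trapped geodesics. Burq, Guillarmou and Hassell \cite{BGH} removed it for hyperbolic trapped sets that are thin enough to satisfy a pressure condition. For negatively curved surfaces this condition was dropped by Huang, Sogge, Tao and Zhang \cite{HSTZ} (see also \cite{Zh}), using spectral gaps that come from the fractal uncertainty principle. Our purpose is to show that for almost every metric neither thinness nor dimension two is needed, and to determine the size of the gap.

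Let $(M,g_0)$ be a connected complete manifold of dimension $n\ge2$. We assume that outside a compact set it is isometric either to finitely many exteriors of balls in $\R^n$, or to the ends of a convex cocompact hyperbolic manifold. Put $c_M=0$ in the first case and $c_M=(n-1)^2/4$ in the second. There is a smooth proper function $\fr\ge0$ such that, for large $R_0$, along geodesics
\begin{equation}\label{i.3}
\fr\ge R_0\ \text{ and }\ \dot\fr=0\quad\Longrightarrow\quad\ddot\fr>0 .
\end{equation}
Let $D=\{\fr<R_0\}$, and let $\mathcal X$ be the space of smooth real functions vanishing outside $D$. We consider the metrics $g=e^{2\varphi}g_0$, $\varphi\in\mathcal X$. In \eqref{m.1} we define a compactly supported probability measure on $\mathcal X$. A property holds for {\em almost every metric} if, for each $\varphi_0\in\mathcal X$, it holds for $e^{2(\varphi_0+\varphi)}g_0$ with probability one. This is the notion of prevalence from \cite{HSY}, and it implies density in $C^\infty$.

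Let $\Phi_t$ be the Hamilton flow of $|\xi|_g^2/2$. The trapped set $K_g\subset S^*M$ is the union of the bounded unit speed orbits. By \eqref{i.3} it is compact and lies over $D$, and we assume that it is not empty. It is {\em hyperbolic} if the tangent bundle of $S^*M$ over $K_g$ splits continuously and invariantly into the flow direction and two bundles $E^s$, $E^u$, which are exponentially contracted as $t\to+\infty$ and $t\to-\infty$, respectively. This is an open condition on $g$, and it always holds in negative curvature. Let
\[
J_t(z)=\bigl|\det d\Phi_t|_{E^u(z)}\bigr|,\qquad
\mathrm{Pr}(s)=\lim_{\e\to0}\limsup_{t\to\infty}\frac1t\log\sup_{S}\sum_{z\in S}J_t(z)^{-s},
\]
where $S$ runs over the $(\e,t)$-separated subsets of $K_g$. The number
\[
\gamma(g)=-\mathrm{Pr}(1)
\]
is the classical escape rate. It is always positive, since the flow preserves volume and so has no attractors (see \cite{BR}). The pressure condition is the much stronger requirement $\mathrm{Pr}(1/2)<0$.

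\begin{theorem}\label{stthm}
The following holds for almost every metric $g$. If $K_g$ is hyperbolic, $(p,q)$ is as in \eqref{i.2} and $P=\sqrt{-\Delta_g}$, then
\begin{equation}\label{i.4}
\|e^{it\Delta_g}f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\bigl\|(\log(2+P))^{1/p}f\bigr\|_{L^2(M)} .
\end{equation}
If, in addition, the sectional curvatures of $g$ are nonpositive, then for every real $V\in L^{n/2+\delta}(M)$, $\delta>0$, and in particular for $V=0$,
\begin{equation}\label{i.5}
\|e^{-itH_V}f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\|f\|_{L^2(M)} .
\end{equation}
\end{theorem}

At frequency $\la$ these bounds are known, for $V=0$, on time intervals of length $\la^{-1}\log\la$. What has to be shown is that the solution leaves every compact set after a bounded number of such intervals. This is a statement about the resolvent
\[
R(\la)=(-\Delta_g-c_M-\la^2)^{-1}:\ L^2_{\rm comp}(M)\to L^2_{\rm loc}(M).
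\]
It continues meromorphically from $\Im\la>0$ to $\Re\la>0$, and its poles are the resonances (see \cite{DZ}). Our main result is the following.

\begin{theorem}\label{mainthm}
The following holds for almost every metric $g$. If $K_g$ is hyperbolic and $0<b<\gamma(g)/2$, then there are $\la_0$ and $C_0$ such that there are no resonances in
\[
\Re\la\ge\la_0,\qquad -b\le\Im\la\le0,
\]
and in this region, for $\chi\in C_0^\infty(M)$,
\begin{equation}\label{i.6}
\|\chi R(\la)\chi\|_{L^2\to L^2}\le C_\chi|\la|^{-1+C_0|\Im\la|}\log|\la| .
\end{equation}
Furthermore, the value $\gamma(g)/2$ is sharp if $g$ has negative curvature: for every $b>\gamma(g)/2$ there are infinitely many resonances with $\Im\la>-b$.
\end{theorem}

Under the pressure condition a gap of size $-\mathrm{Pr}(1/2)$ is due to Ikawa \cite{Ik} for obstacles and to Nonnenmacher and Zworski \cite{NZ} for smooth Hamiltonians. Small improvements are in \cite{Na} and \cite{PS}. Zworski \cite{Zw} conjectured that every hyperbolic trapped set gives some gap. In dimension two this was proved by Bourgain and Dyatlov \cite{BD} in constant curvature, by Vacossin \cite{Va} for obstacles and by Tao \cite{Ta} in variable negative curvature.

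For a hyperbolic manifold whose limit set has dimension $\delta_\Gamma$ one has $\gamma=n-1-\delta_\Gamma$. In the variable $s=\frac{n-1}2-i\la$ the line $\Im\la=-\gamma/2$ is then $\Re s=\delta_\Gamma/2$. Jakobson and Naud \cite{JN} conjectured, for surfaces, that this line is the exact edge of the high frequency resonances. Faure and Weich \cite{FW} discuss the analogous prediction for generic open maps. Magee and Naud \cite{MN} reached the same line for random covers of large degree, but in bounded frequency windows. Theorem~\ref{mainthm} gives both halves of the prediction for almost every negatively curved metric.

The heuristic behind $\gamma/2$ is the diagonal approximation \cite{Berry}, in which different orbits contribute orthogonally. We prove it, on average, for times $T=C\log\la$ with $C$ arbitrarily large. A small conformal change of the metric shifts the phase of an orbit by the integral of the conformal factor along it. Two orbits therefore decouple unless they nearly trace out the same set, and each orbit has only $e^{o(T)}$ such partners. Since $C$ is large we can afford to lose fixed powers of $\la$, and so it is enough to estimate a Hilbert--Schmidt norm. The decomposition into words and the bound for a single word follow Anantharaman \cite{An} and \cite{NZ}. Random perturbations have been used to decouple phases by Gossart \cite{Go} for partially expanding maps, and by Ingremeau and Vogel \cite{IV} and Moy \cite{Mo} for perturbations of closed systems. In our case a single smooth metric is drawn once and serves for all frequencies.

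The paper is organized as follows. In \S\ref{ressec} we prove the first part of Theorem~\ref{mainthm}, and in \S\ref{stsec} we deduce Theorem~\ref{stthm}. Sharpness is proved in \S\ref{sharpsec}. An appendix contains the facts about hyperbolic sets that we need.

\section{Resolvent estimates for random metrics}\label{ressec}

Put $r_l=2^{-\sqrt l}$. For each large $l$ let $\{x_{l,i}\}_i$ be a maximal $r_l$-separated subset of $\{x\in D:d_{g_0}(x,\partial D)\ge4r_l\}$. Choose $0\le\psi_{l,i}\le1$ equal to one on $B(x_{l,i},2r_l)$ and vanishing outside $B(x_{l,i},3r_l)$, with $\|\psi_{l,i}\|_{C^m}\le C_mr_l^{-m}$. Let $\om_{l,i}$ be independent random variables with a common density in $C_0^\infty(\R)$ whose support is $[-1,1]$. Set
\begin{equation}\label{m.1}
\varphi_\om=\sum_l2^{-l}\sum_i\om_{l,i}\psi_{l,i},\qquad g_\om=e^{2(\varphi_0+\varphi_\om)}g_0 .
\end{equation}
The map $\om\mapsto g_\om$ is continuous from the product topology to $C^\infty$, so these metrics form a compact family.

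We let operators act on half-densities, so that $L^2(M)$ does not depend on $\om$, and write
\[
H_\om=-\tfrac h2\Delta_{g_\om},\qquad U_\om(t)=e^{-itH_\om},\qquad 1/h\in\mathbb N .
\]
We use the semiclassical calculus in the classes $S_\delta$, $\delta<1/2$, and Egorov's theorem for bounded times (see \cite{Zw2}). These are uniform in $\om$.

Fix a Riemannian distance $d$ on $T^*M$. A {\em $\rho$-pseudo-orbit} is a sequence $z_0,\dots,z_T$ with $d(\Phi_1z_j,z_{j+1})\le\rho$. Fix $\om_*$ such that $g_*=g_{\om_*}$ has a hyperbolic trapped set $K_*$, and let
\[
0<b<b_1<b_2<\gamma(g_*)/2 .
\]
The next lemma is proved in the appendix.

\begin{lemma}\label{dyn}
For each small $\e_0>0$ there are an integer $t_0$, finitely many open sets $W_a\subset T^*M$ covering $K_*$, numbers $J_a>0$ with
\begin{equation}\label{m.2}
\sum_aJ_a^{-1}\le e^{-2b_2t_0},
\end{equation}
and a neighborhood $\cN$ of $\om_*$, such that the flow of each $g_\om$, $\om\in\cN$, has the following properties.
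\begin{itemize}
\item[(i)] If $z,z'\in W_a$, then $d(\Phi_tz,\Phi_tz')\le\e_0/2$ for $0\le t\le t_0$.
\item[(ii)] If $\Phi_{jt_0}z\in W_{a_j}$ for $0\le j<m$, then $\|\wedge^{n-1}d\Phi_{mt_0}(z)\|\ge\prod_jJ_{a_j}$.
\item[(iii)] Suppose that two $\rho$-pseudo-orbits in $\bigcup W_a$ satisfy $d(z_j,z_j')\le\e_0$ for all $j$ and $d(z_j,z_j')\le\rho$ for $j=0,T$. Then $d(z_j,z_j')\le CT^2\rho$ for all $j$.
\end{itemize}
\end{lemma}

Let $\cU$ be a neighborhood of $K_*$ with compact closure in $\bigcup W_a\cap\{x\in D,\ 1/2<|\xi|<2\}$. There is a smaller neighborhood $\cU_0$ such that
\begin{equation}\label{m.3}
\text{every orbit segment with both ends in $\overline{\cU_0}$ lies in $\cU$.}
\end{equation}
Otherwise, by \eqref{i.3}, a limit of such segments would be a trapped orbit through a point of $\partial\cU$. Fix a compactly supported operator $A=\operatorname{Op}_h(\chi_0)$, where $\chi_0\in C_0^\infty(\cU_0;[0,1])$ equals one near $K_*$. Let $\Gamma^+\subset S^*M$ be the closed invariant set of points with bounded backward orbit. These orbits converge to $K_*$, locally uniformly, so for some multiple $t_1$ of $t_0$
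\begin{equation}\label{m.4}
\Gamma^+\cap\Phi_{-t_1}(\WF(A))\cap\WF(I-A)=\emptyset .
\end{equation}
By \eqref{i.3}, the sets $K_g$ and $\Gamma^+$ are upper semicontinuous in $g$. We may therefore shrink $\cN$ so that for all $\om\in\cN$ we have $\chi_0=1$ near $K_{g_\om}$, \eqref{m.4} holds, and \eqref{m.3} holds for segments of duration $t_1$. We take $\cN$ closed and defined by finitely many coordinates.

\begin{proposition}\label{mainprop}
There are $C_0$ and integers $N=N(h)$, with $T=Nt_1\le C_0\log(1/h)$, such that for almost every $\om\in\cN$ and all but finitely many $h$
\begin{equation}\label{m.5}
\bigl\|(AU_\om(t_1))^NA\bigr\|_{L^2\to L^2}\le he^{-bT}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of the first part of Theorem~\ref{mainthm}]
It suffices to treat rational $b$. The set of $\om$ with hyperbolic trapping and $\gamma(g_\om)>2b$ is covered by countably many neighborhoods $\cN$ of its own points. So we may fix $\om\in\cN$ satisfying \eqref{m.5}.

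Let $|\Re\la-1/h|\le1$ and $-b\le\Im\la\le0$, and let $\chi$ equal one on a large compact set. Let $u=R(\la)\chi f$, or let $u$ be a resonant state and $f=0$. We use the standard outgoing estimates \cite[\S6.2]{DZ}. Since $A$ is elliptic on the trapped set,
\begin{equation}\label{m.6}
\|\chi u\|\le C\|Au\|+Ch\|f\| .
\end{equation}
Also, if $Q$ is compactly supported and compactly microlocalized, then
\begin{equation}\label{m.7}
\|Qu\|\le Ch\|f\|+O(h^\infty)\|\chi u\|\qquad\text{if }\ \WF(Q)\cap\Gamma^+=\emptyset .
\end{equation}

We have $(H_\om-\zeta)u=\frac h2\chi f$, where $\zeta=\frac h2(\la^2+c_M)$ and $\Im\zeta=\Im\la+O(h)$. Let $\chi_1$ be supported where $\chi=1$, and equal to one near all orbits of duration $t_1$ that end in $\WF(A)$. By Duhamel's formula, $Au=e^{it_1\zeta}AU_\om(t_1)\chi_1u$ up to an error bounded by the right side of \eqref{m.7}. By \eqref{m.4} and Egorov's theorem, $AU_\om(t_1)(\chi_1-A)=AU_\om(t_1)Q+O(h^\infty)$ with $Q$ as in \eqref{m.7}. Hence
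\[
Au=e^{it_1\zeta}AU_\om(t_1)Au+v,\qquad \|v\|\le Ch\|f\|+O(h^\infty)\|\chi u\| .
\]
We iterate this $N$ times, using $\|A\|\le1+O(h)$. By \eqref{m.5} and \eqref{m.6},
\[
\|\chi u\|\le Ch\|\chi u\|+CNe^{|\Im\la|T}h\|f\| .
\]
For small $h$ the first term on the right is absorbed. This excludes resonant states, by unique continuation, and gives \eqref{i.6}.
\end{proof}

We now set up the proof of Proposition~\ref{mainprop}. Fix $c>0$ so small that the factors $e^{C\tau}$ produced by Gronwall's inequality are at most $h^{-1/(100n)}$ when $\tau\le c\log(1/h)$. Let $\tau$ be the largest such multiple of $t_1$. Fix an integer $k$ and $0<\e<1/100$ with
\begin{equation}\label{m.8}
\tfrac12kc\,(b_1-b)\ge2n+3,\qquad 10n\e\le\tfrac12c\,(b_2-b_1),
\end{equation}
the second inequality being strict, and put
\[
T=k\tau,\qquad\rho=h^{1/2-\e},\qquad B=(AU_\om(t_1))^{\tau/t_1}.
\]

We use only one level of the series \eqref{m.1}. Choose $l$ so that $\theta=2^{-l}\in(\frac12h^{9/10},h^{9/10}]$, and write $r=r_l$, $\psi_i=\psi_{l,i}$ and $\om_i=\om_{l,i}$. Note that
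\begin{equation}\label{m.9}
\log(1/r)\approx\sqrt{\log(1/h)},\qquad\text{so that }\ r=h^{o(1)}\ \text{ and }\ T=r^{-o(1)} .
\end{equation}
For small $h$ the $\om_i$ are not among the coordinates that define $\cN$. We freeze all the other variables, with $\om\in\cN$, and let $\E$ denote the expectation in the $\om_i$. Let $g'$ be the metric obtained by setting all $\om_i=0$. Then $g_\om-g'=O(h^{4/5})$ in every $C^m$. Unless we say otherwise, $\Phi_t$ is now the flow of $g'$.

Let $\{z_\nu\}$ be a maximal $\rho$-separated subset of $\cU_0$. Quantize a partition of unity on $\cU_0$ subordinate to the balls $B(z_\nu,2\rho)$, with symbols bounded in $S_{1/2-\e}$, and call the resulting operators $\Pi_\nu$. Then
\begin{equation}\label{m.10}
B^kA=\sum_wU_wA+O(h^\infty),\qquad U_w=\Pi_{\nu_k}B\,\Pi_{\nu_{k-1}}\cdots B\,\Pi_{\nu_0},
\end{equation}
where $w=(\nu_0,\dots,\nu_k)$ runs over $h^{-O(1)}$ words.

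Call $w$ {\em admissible} if there is a $C_1\rho$-pseudo-orbit $z_0(w),\dots,z_T(w)$ in $\cU$ with $z_{j\tau}(w)=z_{\nu_j}$, where $C_1$ is a large constant. Fix one for each such $w$. For $0\le j<T/t_0$ choose $a_j$ so that $W_{a_j}$ contains a ball of fixed radius about $z_{jt_0}(w)$. We call $(a_j)$ the {\em itinerary} of $w$ and put $J(w)=\prod_jJ_{a_j}$. Finally, let
\[
\ell_i(\nu)=\frac\theta h\int_0^\tau\bigl(\psi_i|\xi|_{g'}^2\bigr)(\Phi_tz_\nu)\,dt,\qquad
\ell_i(w)=\sum_{j<k}\ell_i(\nu_j),
\]
and write
\begin{equation}\label{m.11}
w\sim w'\qquad\text{if }\ |\ell_i(w)-\ell_i(w')|<h^{-1/20}\ \text{ for all }i .
\end{equation}

We need three lemmas, whose proofs we give at the end of the section. They are uniform in the frozen variables.

\begin{lemma}\label{word}
If $w$ is not admissible, then $\|U_w\|_\HS=O(h^\infty)$. If it is, then
\[
\|U_w\|_\HS^2\lesssim h^{-10nk\e}J(w)^{-1}.
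\]
\end{lemma}

\begin{lemma}\label{orth}
If $w$ and $w'$ are admissible and $w\not\sim w'$, then $\E\langle U_w,U_{w'}\rangle_\HS=O(h^\infty)$.
\end{lemma}

\begin{lemma}\label{count}
With $w$ and $w'$ running over admissible words,
\[
\sum_wJ(w)^{-1}\le h^{-2n}e^{-2b_2T},\qquad\max_w\#\{w':w'\sim w\}\le h^{-2n}e^{o(T)} .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{mainprop}]
By the three lemmas and \eqref{m.8}, for small $h$
\begin{align*}
\E\Bigl\|\sum_wU_w\Bigr\|^2_\HS
&\le\sum_{w\sim w'}\tfrac12\E\bigl(\|U_w\|_\HS^2+\|U_{w'}\|_\HS^2\bigr)+O(h^\infty)\\
&\le h^{-4n-10nk\e}e^{-2b_2T+o(T)}\le h^{-4n}e^{-2b_1T}.
\end{align*}
By Chebyshev's inequality and Fubini's theorem, outside a subset of $\cN$ of probability at most $h^2$,
\[
\Bigl\|\sum_wU_w\Bigr\|_{L^2\to L^2}\le h^{-2n-1}e^{-b_1T}\le h^2e^{-bT}.
\]
Since $1/h$ runs over the integers, \eqref{m.5} follows from \eqref{m.10} and the Borel--Cantelli lemma.
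\end{proof}

\begin{proof}[Proof of Lemma~\ref{word}]
Insert a partition of unity at scale $\rho$ after each unit of time. By Egorov's theorem, two consecutive cells contribute $O(h^\infty)$ unless the second is within $O(\rho)$ of the image of the first under $\Phi_1$. Here we may use the flow of $g'$, because $h^{4/5}\ll\rho$. After $j$ steps at most $C^j$ sequences of cells survive, each giving an operator of norm at most $C^j$. Since $C^T=h^{-O(1)}$, the total error is $O(h^\infty)$. A surviving sequence passes within $O(\rho)$ of $\WF(A)$ at the positive multiples of $t_1$, so by \eqref{m.3} it is an $O(\rho)$-pseudo-orbit in $\cU$. As $\|\Pi_\nu\|_\HS\lesssim h^{-n\e}$, this proves the first assertion.

For the second, let $e_z$ be the standard normalized coherent state at $z$ in a local chart. We have $\Pi_\nu=E_\nu\Pi_\nu E_\nu+O(h^\infty)$, where
\[
E_\nu=(2\pi h)^{-n}\int_{d(z,z_\nu)\le3\rho}\langle\,\cdot\,,e_z\rangle e_z\,dz .
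\]
The measure here has mass $O(h^{-2n\e})$. Hence
\begin{equation}\label{m.12}
\|E_{\nu'}BE_\nu\|\lesssim h^{-4n\e}\sup\bigl\{|\langle Be_z,e_{z'}\rangle|:\ d(z,z_\nu)\le3\rho,\ d(z',z_{\nu'})\le3\rho\bigr\}.
\end{equation}

Consider a normalized Gaussian whose Wigner function has covariance $\frac h2FF^t$, with $F$ symplectic. By the propagation of coherent states \cite{CR}, $U_\om(1)$ maps it to the Gaussian transported by the linearized flow of $g_\om$. The $L^2$ error, which comes from the cubic Taylor remainder of the Hamiltonian, is $O(h^{1/2}\|F\|^3)$. The same is true of a change of chart, while $A$ acts as a scalar of modulus at most one with no larger error. Summing over $\tau$ steps, we find that $Be_z$ is within $O(h^{1/4})$ of such a scalar times a Gaussian, where now $F$ is the differential at $z$ of the time $\tau$ flow of $g_\om$.

Integrating the product of the two Wigner functions shows that the squared overlap of this Gaussian with $e_{z'}$ is at most
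\[
2^n\det(I+FF^t)^{-1/2}\le2^n\|\wedge^{n-1}F\|^{-1}.
\]
Since $\|\wedge^{n-1}F\|\lesssim h^{-1/100}$, the error $O(h^{1/4})$ is absorbed, and
\[
|\langle Be_z,e_{z'}\rangle|\lesssim\|\wedge^{n-1}F\|^{-1/2}.
\]
If $\nu=\nu_j$, the orbit of $z$ stays within $h^{1/3}$ of the $j$-th block of the pseudo-orbit of $w$. So Lemma~\ref{dyn}(ii) applies with the corresponding part of the itinerary. Multiplying the $k$ bounds \eqref{m.12} gives $\|U_w\|_\HS\lesssim h^{-(4k+1)n\e}J(w)^{-1/2}$, which suffices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{orth}]
Fix $i$. We claim that, if $\nu=\nu_j$, $j<k$, is a letter of an admissible word, then
\begin{equation}\label{m.13}
\bigl\|\partial_{\om_i}^m\bigl(e^{-i\om_i\ell_i(\nu)}B\,\Pi_\nu\bigr)\bigr\|_{L^2\to L^2}\le C_m,\qquad m=0,1,\dots .
\end{equation}
For $m\ge1$ we have $\partial^m_{\om_i}H_\om=h^{-1}\theta^mQ_m$. Here $Q_m$ is a second order semiclassical differential operator with principal symbol $\frac12(-2\psi_i)^m|\xi|^2_{g_\om}$, and by \eqref{m.9} each derivative of its coefficients is $O(h^{-o(1)})$. Put $q(t)=(\psi_i|\xi|^2_{g'})(\Phi_tz_\nu)$. Multiplying $B$ by $e^{-i\om_i\ell_i(\nu)}$ amounts to replacing $H_\om$ by $H_\om+h^{-1}\theta\om_iq(t)$. By Duhamel's formula, the derivative in \eqref{m.13} is then a finite sum of integrals over at most $m$ times $t\in[0,\tau]$. At each of these times one of the operators
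\[
h^{-1}\theta\,(Q_1+q(t)),\qquad h^{-1}\theta^{m'}Q_{m'}\quad(m'\ge2)
\]
is inserted into the evolution.

These differential operators preserve microlocalization at scale $\rho$. So the argument at the start of the previous proof shows that, up to $O(h^\infty)$, each of them acts on a function microlocalized within $h^{1/3}$ of $\Phi_tz_\nu$. There the symbol of $Q_1+q(t)$ is $O(h^{1/3-o(1)})$. As $h^{-1}\theta\le h^{-1/10}$, every insertion contributes $O(h^{1/5})$, which more than compensates for the time integration. This proves \eqref{m.13}.

It follows that $\langle U_w,U_{w'}\rangle_\HS=e^{i\om_i(\ell_i(w)-\ell_i(w'))}G(\om)$, where $|\partial_{\om_i}^mG|\le C_mh^{-n}$ for all $m$. Choose $i$ for which \eqref{m.11} fails. Since $\om_i$ has a density in $C_0^\infty$, each integration by parts in $\om_i$ gains $h^{1/20}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
We first note that
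\begin{equation}\label{m.14}
\begin{gathered}
\text{a family of admissible words whose pseudo-orbits are pairwise}\\
\text{$\e_0$-close at all times has at most $h^{-2n}$ elements.}
\end{gathered}
\end{equation}
Indeed, there are $O(\rho^{-4n})=O(h^{-2n+4n\e})$ choices for $(\nu_0,\nu_k)$. By Lemma~\ref{dyn}(iii), there are then $O(T^{4n})$ choices for each other letter. Words with a common itinerary form such a family, by Lemma~\ref{dyn}(i). So the first inequality follows from \eqref{m.2}.

For the second, let $\cO(w)$ be the union of the $k$ segments $\{\Phi_tz_{\nu_j}:0\le t\le\tau\}$. Suppose that $w'\sim w$ and that $x$ is in the projection of $\cO(w')$ to $M$. Some $\psi_i$ equals one on $B(x,r)$, and so $\ell_i(w')\gtrsim h^{-1/10}r\gg h^{-1/20}$. Hence $\ell_i(w)>0$, which means that $x$ is within $O(r)$ of the projection of $\cO(w)$.

Next we pass from positions to directions:
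\begin{equation}\label{m.15}
\begin{gathered}
\text{if a geodesic arc of length $r^{1/2}$ is within $O(r)$ of a union of $O(T)$}\\
\text{unit geodesic arcs, then its unit tangent vectors are, up to sign,}\\
\text{within $r^{1/3}$ of a unit tangent vector to one of these arcs.}
\end{gathered}
\end{equation}
To see this, cut the union into $m=O(T)$ arcs that are short compared with the injectivity radius, and place $m+1$ equally spaced points on the given arc. Two of them, at distance at least $r^{1/2}/m$, are within $O(r)$ of the same short arc. The angle between the two arcs is therefore $O(Tr^{1/2})$, and \eqref{m.9} gives \eqref{m.15}.

Thus each $z_j(w')$ is within $O(r^{1/3})$ of a covector $\kappa y$ with $y\in\cO(w)$ and $1/4\le|\kappa|\le4$. Let $\tau_1\approx\log(1/r)$ be an integer with $e^{C\tau_1}r^{1/3}\le r^{1/4}$. For each multiple $j$ of $\tau_1$, record $\kappa$ and the time parameter of $y$ to within $T^{-2}$, together with the segment that contains $y$. Two covectors $\kappa y$ with the same record travel along the same geodesic and remain $O(1/T)$-close for time $\tau_1$. Consequently the words $w'$ with a given list of records form a family as in \eqref{m.14}. By \eqref{m.9} the number of lists is at most
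\[
(CT^5)^{1+T/\tau_1}=e^{o(T)},
\]
which completes the proof.
\end{proof}

\section{Strichartz estimates on manifolds with hyperbolic trapping}\label{stsec}

Fix a metric for which \eqref{i.6} holds with some $b>0$. Nothing in this section is random. Let $\beta\in C_0^\infty((1/2,2))$ be a real Littlewood--Paley bump function and let $\chi\in C_0^\infty(M)$ be real.

\begin{lemma}\label{escape}
There is a $C_2$ such that, for large $\la$, the kernel of $\chi e^{it\Delta_g}\beta^2(P/\la)\chi$ is $O(\la^{-1})$ whenever $|t|\ge C_2\la^{-1}\log\la$.
\end{lemma}

\begin{proof}
Taking adjoints, we may assume that $t>0$. Put $m(\mu)=\beta^2(\sqrt{\mu^2+c_M}/\la)$. By Stone's formula the operator equals
\[
\frac{e^{-itc_M}}{\pi i}\int_0^\infty e^{-it\mu^2}m(\mu)\,\chi\bigl(R(\mu)-R(\bar\mu)^*\bigr)\chi\,\mu\,d\mu .
\]
Extend $m$ almost analytically, with $\bar\partial m=O((|\Im\mu|/\la)^N)$ for all $N$, and move the contour to $\Im\mu=-b$. In this strip the first resolvent is bounded by \eqref{i.6}, and the second is $O(1/|\Im\mu|)$ by the spectral theorem. So the $L^2$ operator norm is at most $C\la^Ce^{-b\la t/2}+C_N\la^{-N}$. This is $O(\la^{-10n})$ if $C_2$ is large. Interpolating with the trivial bound $O(\la^{4n})$ from $H^{-2n}$ to $H^{2n}$, we get a bound $O(\la^{-1})$ from $H^{-n}$ to $H^n$. Sobolev embedding then gives the lemma.
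\end{proof}

\subsection*{Proof of Theorem~\ref{stthm}}
If $\chi$ equals one on a large enough compact set, then
\[
\|(1-\chi)e^{it\Delta_g}f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\|f\|_{L^2},
\]
with no assumption on trapping. See \cite{BT} and \cite{Mi} for Euclidean ends and \cite{Bc} for hyperbolic ends. By the local Littlewood--Paley inequality and $p,q\ge2$, the case $V=0$ reduces to
\begin{equation}\label{d.1}
\|\chi e^{it\Delta_g}\beta(P/\la)f\|_{L^p_tL^q_x([0,1]\times M)}\lesssim\Lambda\|f\|_{L^2},\qquad\la\gg1 .
\end{equation}
Here $\Lambda=(\log\la)^{1/p}$ in general, and $\Lambda=1$ if the curvature is nonpositive.

Divide $[0,1]$ into consecutive intervals $I_j$ of length $C_2\la^{-1}\log\la$, the last one possibly shorter. Let $S_j$ be the operator in \eqref{d.1} restricted to $t\in I_j$. Then $\|S_j\|\lesssim\Lambda$. In general this follows by adding $O(\log\la)$ of the lossless bounds of \cite{BGT} for intervals of length $\la^{-1}$. In the second case it is the theorem of \cite{HSTZ} that $e^{it\Delta_g}\beta(P/\la)$ satisfies all the estimates with exponents \eqref{i.2} without loss on intervals of length $\la^{-1}\log\la$, on any complete manifold of bounded geometry and nonpositive curvature.

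Let $F_j$ be the restriction of $F\in L^{p'}_tL^{q'}_x$ to $I_j$. Applying Lemma~\ref{escape} to the pairs with $|j-j'|\ge2$, and using $p'\le2$, we obtain
\[
\Bigl\|\sum_jS_j^*F_j\Bigr\|_{L^2}^2\lesssim\Lambda^2\sum_j\|F_j\|^2_{L^{p'}_tL^{q'}_x}+\la^{-1}\|F\|^2_{L^{p'}_tL^{q'}_x}\lesssim\Lambda^2\|F\|^2_{L^{p'}_tL^{q'}_x}.
\]
This is the dual of \eqref{d.1}. So we have \eqref{i.4}, and also \eqref{i.5} for $V=0$.

To add a potential, choose $(p_1,q_1)$ as in \eqref{i.2} with $1/q_1'-1/q_1=1/(n/2+\delta)$. Then $p_1>2$. By the Christ--Kiselev lemma, the Duhamel operator maps $L^{p_1'}_tL^{q_1'}_x$ to $L^p_tL^q_x$ for every pair in \eqref{i.2}. On a time interval $I$, H\"older's inequality gives
\[
\|Vu\|_{L^{p_1'}_tL^{q_1'}_x}\le|I|^{1-2/p_1}\|V\|_{L^{n/2+\delta}}\|u\|_{L^{p_1}_tL^{q_1}_x}.
\]
The Duhamel series for $e^{-itH_V}f$ therefore converges in these norms when $|I|$ is small. Covering $[0,1]$ by finitely many such intervals yields \eqref{i.5}.\qed

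\section{Sharpness of the resonance gap}\label{sharpsec}

We now prove the last part of Theorem~\ref{mainthm}. The curvature is negative, so the ends are hyperbolic. We shall bound a long time wave trace from above using the resonances and from below using the closed geodesics.

Let $h$ be dyadic, and put $\tau=c\log(1/h)$ and $T=k\tau$. Here $c$ is small, depending only on the compact family \eqref{m.1}, and $k\ge3$ is a fixed integer. We keep the notation $\theta$, $r$, $\psi_i$, $\om_i$, $g'$, $\E$ and $\tau_1$ from \S\ref{ressec}. Let $\eta\in C_0^\infty(\R)$ be positive on $(0,1)$ and zero elsewhere, and let $\eta_k$ be its $k$-fold convolution. Set
\[
S(\la)=\operatorname{0-tr}\int\eta_k(t-T)e^{it\la}\cos\bigl(t\sqrt{-\Delta_g-c_M}\bigr)\,dt,\qquad h^{-99/100}\le\la\le h^{-1},
\]
where $\operatorname{0-tr}$ is the finite part of the integral of the kernel over the diagonal.

Borthwick's Poisson formula \cite{Bo} says that, for $t>0$, the $0$-trace of the wave group is $\frac12\sum_je^{-it\la_j}$ plus a fixed multiple of $\cosh(t/2)(\sinh(t/2))^{-n}$. The $\la_j$ are the resonances in the whole plane, which are symmetric about the imaginary axis, together with some points on that axis. There are $O(R^n)$ of them with $|\la_j|\le R$. Therefore, if there are only finitely many resonances with $\Im\la>-b$, then
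\begin{equation}\label{s.1}
|S(\la)|\le Ch^{-n}e^{-bT}.
\end{equation}

Oriented closed geodesics $\alpha$ correspond to nontrivial free homotopy classes, so we can follow them as $\om$ varies. Let $L_\alpha$ be the length of $\alpha$, $L_\alpha^\#$ its primitive length and $J_\alpha$ its unstable Jacobian. Put
\[
\ell_i(\alpha)=\frac\theta h\int_\alpha\psi_i\,ds,
\]
computed in the metric $g'$. All sums below run over the $\alpha$ whose $g'$-length lies in $[T-1,T+k+1]$.

\begin{lemma}\label{trace}
For any fixed $N$ we have, locally uniformly among the negatively curved $g_\om$,
\[
S(\la)=\sum_\alpha c_\alpha(\la)e^{i\la L_\alpha}+O(h^N),\qquad
c_\alpha(\la)=c_0m_\alpha+O(h^{1/2}J_\alpha^{-1/2}).
\]
Here $c_0\ne0$ is a constant, and $m_\alpha\approx\eta_k(L_\alpha-T)L_\alpha^\#J_\alpha^{-1/2}$ is nonnegative and independent of $\la$. Moreover, each $\om_i$-derivative of $c_\alpha(\la)e^{i\la L_\alpha-ih\la\om_i\ell_i(\alpha)}$ is $O(1)$.
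\end{lemma}

\begin{proof}
On the universal cover, let $G(x,y)$ be the kernel of $\int\eta(t-\tau)e^{it\la}\cos(t\sqrt{-\Delta_g-c_M})\,dt$. It vanishes for $d_g(x,y)>\tau+1$. By the Hadamard parametrix (see \cite{Be}),
\[
G(x,y)\sim\la^{\frac{n-1}2}e^{i\la d_g(x,y)}\sum_{m\ge0}\la^{-m}u_m(x,y),\qquad
u_0=c_n\,\eta(d_g(x,y)-\tau)\,j(x,y)^{-1/2}.
\]
Here $c_n\ne0$, $j$ is the volume density of geodesic spheres, and $u_m$ is supported where $\tau\le d_g\le\tau+1$. By Gronwall's inequality, derivatives of order $m'$ of $u_m$ and of $d_g$ are $O(e^{C(1+m+m')\tau})$ there. This includes $\om_i$-derivatives, each of which carries an extra factor $\theta h^{-o(1)}$.

The operator defining $S(\la)$ lifts to $2^{k-1}G^k$, up to a kernel that is $O(h^\infty)$ and vanishes for $d_g>T+k$. Indeed, the cross terms in the $k$-th power of the multiplier of $G$ are $O(h^\infty)$ and rapidly decreasing. So we must sum $G^k(x,\sigma x)$ over the deck transformations $\sigma$. This is an oscillatory integral with phase $\la\Psi$, where
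\[
\Psi=d_g(x_1,x_2)+\dots+d_g(x_k,\sigma x_1),\qquad x_1=x .
\]

If $\sigma$ is the identity, the gradient of $\Psi$ in the vertex farthest from $x$ is bounded below. This term is therefore $O(h^\infty)$. It is constant outside the $(T+k)$-neighborhood of $D$, whose volume is $h^{-O(1)}$, so its finite part integral is also $O(h^\infty)$.

The other terms are supported in a compact set of volume $h^{-O(1)}$. We group them into conjugacy classes and integrate $x_1$ modulo the centralizer of $\sigma$. Let $y$ be the largest distance from a vertex to the axis of $\sigma$. In negative curvature both edges at a farthest vertex point toward the axis, and $|\nabla\Psi|\gtrsim\min(1,y)$. Near the axis $|\nabla\Psi|\gtrsim1$ unless the vertices come in order. So the critical set consists of the ordered configurations on the axis, where $\Psi=L_\alpha$.

The Hessian in the $k(n-1)$ transversal variables has diagonal blocks comparable to the identity, and off-diagonal blocks that are exponentially small in $\tau$. It is therefore positive definite, with determinant comparable to one. On the critical set $\prod_jj(x_j,x_{j+1})\approx J_\alpha$, because the second fundamental forms of spheres converge exponentially to those of horospheres. Stationary phase in the transversal variables gives the stated leading term. Each further term gains $\la^{-1}e^{C\tau}\le h^{3/4}$, and we let $c_\alpha$ be the sum of sufficiently many terms.

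Finally, by the implicit function theorem each $\om_i$-derivative of $c_\alpha$ or $L_\alpha$ gains $h^{4/5}$. The first variation formula gives $\partial_{\om_i}L_\alpha=h\ell_i(\alpha)$ at $g'$. This proves the last assertion.
\end{proof}

Fix a real even $F\in C_0^\infty((-1,1))$ with $\hat F\ge0$ and $\hat F(0)>0$, and put
\[
X=h\int_{h^{-99/100}}^{h^{-1}}F(h\la)\Bigl|\sum_\alpha c_\alpha(\la)e^{i\la L_\alpha}\Bigr|^2d\la=X_{\rm near}+X_{\rm far}.
\]
Here $X_{\rm near}$ collects the pairs with $\alpha\sim\alpha'$, defined as in \eqref{m.11}, and $X_{\rm far}$ collects the others.

\begin{lemma}\label{far}
Fix $k$ and $b_2>0$. For almost every $\om$ such that $g_\om$ is negatively curved and $\gamma(g_\om)>2b_2$, we have $|X_{\rm far}|\le h^{1/200}e^{-2b_2T}$ for all small dyadic $h$.
\end{lemma}

\begin{proof}
As before, we may work in a neighborhood $\cN$ given by Lemma~\ref{dyn}, with $\e_0$ small compared to the injectivity radius. By Chebyshev's inequality and the Borel--Cantelli lemma, it suffices to show that
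\begin{equation}\label{s.2}
\E|X_{\rm far}|^2\le h^{1/40}e^{-4b_2T+o(T)} .
\end{equation}
Expand the square. By Lemma~\ref{trace} and integration by parts in $\om_i$, the term indexed by $(\alpha_1,\dots,\alpha_4,\la,\la')$ has expectation $O(h^\infty)$ unless
\begin{equation}\label{s.3}
\bigl|h\la\,(\ell_i(\alpha_1)-\ell_i(\alpha_2))-h\la'(\ell_i(\alpha_3)-\ell_i(\alpha_4))\bigr|\le h^{-1/40}\quad\text{for all }i .
\end{equation}
Since $\alpha_1\not\sim\alpha_2$, this confines $h\la$ to an interval of length $2h^{1/40}$ once $\la'$ is given. Since $h\la,h\la'\ge h^{1/100}$, it also forces every point of each $\alpha_j$ to be within $O(r)$ of one of the other three geodesics, as in the proof of Lemma~\ref{count}. So \eqref{s.2} will follow if we show that, over the quadruples with this last property,
\begin{equation}\label{s.4}
\sum\bigl(J_{\alpha_1}J_{\alpha_2}J_{\alpha_3}J_{\alpha_4}\bigr)^{-1/2}\le e^{-4b_2T+o(T)} .
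\end{equation}
We may compute the Jacobians in the metric $g'$, as this changes them by bounded factors.

Choose a base point on each geodesic and cut it into $O(T/\tau_1)$ arcs of length at most $\tau_1$. By \eqref{m.15}, each arc stays within $O(r^{1/4})$ of a {\em partner} arc on a geodesic with a different index. For every arc, record the index and orientation of its partner. Record also the parameters of all the arcs and partners, and the four lengths, to within $\e_0$. There are $(CT)^{O(T/\tau_1)}=e^{o(T)}$ such patterns, so we may fix one.

In each pair consisting of an arc and its partner, color white the parameter interval on the geodesic of higher index. Color all remaining parameters black. The coloring depends only on the pattern, and it consists of $O(T/\tau_1)$ intervals. Every white point is within $O(\e_0)$ of a prescribed point on a geodesic of lower index. Every black point lies on an arc whose partner has higher index, and so it is within $O(\e_0)$ of a prescribed white point.

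To each colored interval $I$ attach the sequence of sets $W_a$ that the geodesic visits at the multiples of $t_0$. By Lemma~\ref{dyn}(i), the white sequences determine all four curves to within $O(\e_0)$. The black sequences do so as well, by induction on the index. Closed geodesics that are this close are freely homotopic, and hence equal. So either collection of sequences determines the quadruple.

Write $\prod_jJ_{\alpha_j}=J_{\rm white}J_{\rm black}$. On the trapped set $\|\wedge^{n-1}d\Phi_t\|\lesssim J_t$. Hence, by Lemma~\ref{dyn}(ii) and \eqref{m.2}, summing the reciprocal Jacobian of $I$ over its sequences gives at most $Ce^{-2b_2|I|}$. The total length is at least $4(T-1)$, so the Cauchy--Schwarz inequality yields
\[
\sum(J_{\rm white}J_{\rm black})^{-1/2}\le\Bigl(\sum J_{\rm white}^{-1}\Bigr)^{1/2}\Bigl(\sum J_{\rm black}^{-1}\Bigr)^{1/2}\le C^{O(T/\tau_1)}e^{-4b_2T}.
\]
This proves \eqref{s.4}.
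\end{proof}

\subsection*{End of the proof of Theorem~\ref{mainthm}}
Let $g=g_\om$ be negatively curved and satisfy the conclusion of Lemma~\ref{far} for all $k$ and all rational $b_2$. Write $\gamma=\gamma(g)$, and suppose that \eqref{s.1} holds for some $b>\gamma/2$.

The pressure is the growth rate of weighted sums over the closed geodesics with lengths in a long enough window (see \cite{PPS}). So, if $k$ is large,
\begin{equation}\label{s.5}
\sum_\alpha J_\alpha^{-1}=e^{-\gamma T+o(T)},\qquad\sum_\alpha m_\alpha^2=e^{-\gamma T+o(T)} .
\end{equation}
Fix such a $k$ with $(2b-\gamma)kc>2n+1$. Then fix a rational $b_2>0$ with $0<(\gamma-2b_2)kc<1/400$.

By the proof of Lemma~\ref{count}, each $\alpha$ satisfies $\alpha'\sim\alpha$ for at most $e^{o(T)}$ geodesics $\alpha'$. Indeed, a list of records and the approximate length now determine the free homotopy class of $\alpha'$. In $X_{\rm near}$ we may therefore replace $c_\alpha$ by $c_0m_\alpha$, and extend the integral down to $\la=0$, with a total error $O(h^{1/100}e^{-\gamma T+o(T)})$. What remains is
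\[
\tfrac12|c_0|^2\sum_{\alpha\sim\alpha'}m_\alpha m_{\alpha'}\hat F\bigl((L_\alpha-L_{\alpha'})/h\bigr)\ge\tfrac12|c_0|^2\hat F(0)\sum_\alpha m_\alpha^2 .
\]
This use of positivity is taken from \cite{JN}. It can be used at our long times because we apply it only to the pairs $\alpha\sim\alpha'$.

By \eqref{s.5} and Lemma~\ref{far} we conclude that $X\ge e^{-\gamma T-o(T)}$. On the other hand, \eqref{s.1} and Lemma~\ref{trace}, with $N$ large, give $X\le Ch^{-2n}e^{-2bT}$. For small $h$ these contradict the choice of $k$.\qed

\subsection*{Some remarks}
Our results do not decide whether a particular metric is exceptional. The metrics of constant curvature form a null set, so the original conjecture of Jakobson and Naud is not settled here. Nor is Zworski's conjecture for every metric.

We have not reached the critical class $V\in L^{n/2}$, $n\ge3$, of \cite{HS}. The perturbation argument in \S\ref{stsec} would require the double endpoint inhomogeneous estimate. On compact manifolds of nonpositive curvature, inhomogeneous estimates on short time intervals were recently obtained by Huang and Quinn \cite{HQ}, and it would be natural to combine their method with Lemma~\ref{escape}.

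\section{Appendix: Pseudo-orbits and Jacobians near a hyperbolic set}

\begin{proof}[Proof of Lemma~\ref{dyn}]
We begin with (iii). On $K_*$ the space $E^u\oplus E^s$ is the common kernel of $d|\xi|_{g_*}$ and $\xi\cdot dx$. For $z$ near $K_*$ let $\Sigma_z$ be a small $(2n-2)$-dimensional disc through $z$, tangent to this kernel and depending smoothly on $z$. Every $z'$ near $z$ is uniquely of the form $\kappa\,\Phi_s(y)$ with $y\in\Sigma_z$, where $\kappa$ dilates the fiber. If $v\in T_z\Sigma_z$ is the coordinate of $y$, then $d(z,z')\approx|v|+|s|+|\kappa-1|$.

Let $(v_j,s_j,\kappa_j)$ be the coordinates of $z_j'$ relative to $z_j$. Since $\Phi_1(\kappa\Phi_sy)=\kappa\,\Phi_{s+\kappa-1}(\Phi_1y)$, we have
\begin{gather*}
v_{j+1}=F_jv_j+O(|v_j|^2+\rho),\qquad\kappa_{j+1}=\kappa_j+O(|v_j|+\rho),\\
s_{j+1}=s_j+O(|\kappa_j-1|+|v_j|+\rho),
\end{gather*}
where $F_j$ is the linearized Poincar\'e map. Choose a continuous norm in which, on $K_*$, $d\Phi_1$ contracts $E^s$ and $d\Phi_{-1}$ contracts $E^u$ by a factor $\vartheta<1$. Extend the norm and the splitting continuously to a neighborhood. Given $\delta>0$, if this neighborhood, $\cN$ and $\e_0$ are small, then
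\[
|v^s_{j+1}|\le\vartheta|v_j^s|+\delta|v_j|+C\rho,\qquad|v_j^u|\le\vartheta|v_{j+1}^u|+\delta|v_j|+C\rho .
\]
We take maxima over $j$ and use $|v_0|+|v_T|\lesssim\rho$. For small $\delta$ this gives $\max|v_j|\lesssim\rho$. It follows that $|\kappa_j-1|\lesssim T\rho$ and $|s_j|\lesssim T^2\rho$, which is (iii).

Next choose $\delta_1>0$ with $2b_2<\gamma(g_*)-3\delta_1$. Let $\{z_a\}$ be a maximal $(\e_0/8,t_0)$-separated subset of $K_*$. The sets
\[
K_a=\{z\in K_*:\ d(\Phi_tz,\Phi_tz_a)\le\e_0/8\ \text{ for }0\le t\le t_0\}
\]
cover $K_*$. If $\e_0$ is small, uniform continuity of $\log J_1$ gives $J_{t_0}\ge e^{-\delta_1t_0}J_{t_0}(z_a)$ on $K_a$. Put $J_a=\frac12e^{-\delta_1t_0}J_{t_0}(z_a)$. By the definition of the pressure, \eqref{m.2} holds when $t_0$ is large.

Let $E^{cs}$ be the sum of $E^s$, the flow direction and the radial direction in the fiber. It is invariant, and $\|d\Phi_t|_{E^{cs}}\|\lesssim1+t$ for $t\ge0$. For large $t_0$, therefore, $d\Phi_{t_0}$ sends the graph of a linear map $E^u\to E^{cs}$ to the graph of a map of at most half the norm. Fix such a $t_0$. Then choose $\delta_2>0$ so small that, at points of $K_a$, the Jacobian of $d\Phi_{t_0}$ on every graph of norm at most $\delta_2$ exceeds $\frac32J_a$.

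By continuity, if $W_a$ is a small enough neighborhood of $K_a$ and $\cN$ is small enough, then (i) holds. Also, at points of $W_a$ the map $d\Phi_{t_0}$ preserves the family of graphs of norm at most $\delta_2$, and has Jacobian at least $J_a$ on them. Iterating this gives (ii).
\end{proof}

\end{document}
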